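\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mf}{\mathfrak}
\newcommand{\bb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[Fourier's law for energy exchange processes]{Fourier's law and
quasi-static transformations for boundary driven energy exchange
processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Fourier's law, hydrodynamic limit, quasi-static
transformations, Clausius inequality, non-gradient systems}

\begin{abstract}
We study energy exchange processes on a $d$-dimensional cylinder, in
contact with two heat baths whose temperatures depend on time. The
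processes are non-gradient, and their rates degenerate at low energy
and are unbounded at high energy. They include the models obtained by
Gaspard and Gilbert from lattices of confined hard disks and spheres.
We prove that in the diffusive time scale the temperature solves a
nonlinear heat equation. In every super-diffusive time scale it follows
the stationary profile, and the heat current obeys Fourier's law. In
particular, Fourier's law holds for the long-time current at arbitrary
bath temperatures. The proof replaces the local conservation of energy,
which entropy bounds do not control, by a local Clausius inequality.
\end{abstract}

\maketitle

\section{Introduction}

The thermodynamics of nonequilibrium states developed in
\cite{bgjl1,bgjl2} describes the response of a diffusive system to a
change of its reservoirs. Its main statements, a Clausius inequality
and its saturation by slow transformations, are deduced from a
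macroscopic transport law. To give them a microscopic meaning one has
to derive this law, both in the diffusive time scale and in the longer
scales in which the system follows its stationary profile. De Masi and
Olla \cite{do} obtained such quasi-static limits for exclusion and zero
range processes and for thermostatted chains of oscillators. Chavez and
Landim \cite{cl} computed the first correction for gradient exclusion
processes.

The prototype of a transport law is Fourier's, whose derivation is a
central problem of the field \cite{blr}. Gaspard and Gilbert
\cite{gg1,gg2} proposed to obtain it in two steps for hard disks or
spheres confined to the cells of a lattice. First, when collisions
between neighbours are rare, the energies of the cells should evolve as
a Markov process, whose rates they computed. Second, the hydrodynamic
limit of this process should be a heat equation with conductivity
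proportional to $\sqrt T$. With the second step in view, the spectral
gap of such processes was studied in \cite{gks,s1} and their
conductivity in \cite{s2}. To our knowledge the second step has
remained open.

Two difficulties meet here. The process is non-gradient, and the method
created for such systems \cite{v,q,fuy,fgw} is based on entropy bounds.
But the energy current and its quadratic variation grow like the powers
$3/2$ and $5/2$ of the energy. They have no exponential moments at
equilibrium, so the entropy does not control them. A similar
obstruction led to the modification of the kinetic energy in
\cite{ovy}. For exchange models it has been avoided when a special
structure is available, such as duality \cite{kmp} or monotonicity
\cite{fis}.

In this article we carry out the second step, in every dimension and in
the presence of time-dependent baths. We consider processes in which
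two neighbours of total energy $S$ interact at a rate of order $S^m$,
and in which a site at temperature $T$ has mean energy $\gamma T$. The
macroscopic equation is
\begin{equation}\label{heat}
\gamma\,\partial_t\Theta=\dv(\kappa\,\Theta^m\nabla\Theta),
\end{equation}
where $\kappa>0$ is given by a variational formula. Theorem \ref{t1}
derives \eqref{heat} in the time scale $N^2$. Theorem \ref{t2} concerns
the time scales $\ell_NN^2$, with no restriction on the growth of
$\ell_N\to\infty$. It states that the system stays in local equilibrium
along the stationary solutions of \eqref{heat}, and that the heat
received from the baths is the one predicted by Fourier's law.

The proof never estimates the energy current in the bulk. We use Yau's
relative entropy \cite{y}, but give to the entropy of each site a
weight equal to the expected temperature $\Theta$. The macroscopic
counterpart of this functional, for a temperature profile $T$, is
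\[
\gamma\int\{T-\Theta-\Theta\log(T/\Theta)\}\,du .
\]
The energy enters it only through its total, which changes only at the
baths. What is needed instead is the local Clausius inequality
\begin{equation}\label{cd}
\partial_t(\gamma\log T)\ \ge\ \dv(\kappa T^{m-1}\nabla T)
+\kappa T^{m-2}|\nabla T|^2 .
\end{equation}
We prove a microscopic version of \eqref{cd}, Theorem \ref{t3}, by
following the entropies of the marginals on the level sets of the
weight. The entropy flux has the size of the collision rate, and this
can be controlled.

The macroscopic functional is the one used for weak--strong uniqueness
in continuum mechanics \cite{daf,fn}. Entropies of marginals have been
used to bound entropy production since \cite{hol,fr}; here their flux
has to be identified exactly. The treatment of the non-gradient terms
follows Varadhan's strategy \cite{v}, and the analysis of closed forms
by orthogonal polynomials has a precedent in \cite{sav}. Our estimates
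give no rate of convergence, so we do not obtain the correction of
order $1/\ell_N$ studied in \cite{cl}. We do not address the first step
of the program of Gaspard and Gilbert.

\section{Notation and main results}

\subsection{The model}

Fix $d\ge1$, $\gamma\ge1$ and $0<m\le1$. Let
$\Omega=(0,1)\times\bb T^{d-1}$ and
$\Lambda_N=\{0,\dots,N\}\times(\bb Z/N\bb Z)^{d-1}$. The faces
$\{x_1=0\}$ and $\{x_1=N\}$ are denoted by $\partial_0\Lambda_N$ and
$\partial_1\Lambda_N$. A configuration
$\eta\in(0,\infty)^{\Lambda_N}$ assigns an energy to each site. For a
finite set $B$ put
\[
S_B=\sum_{x\in B}\eta_x,\qquad \hat T_B=\frac{S_B}{\gamma|B|}.
\]

Let $\pi$ be the Beta$(\gamma,\gamma)$ law. For a bond $b=\{x,y\}$,
$y=x+e_i$, let $\eta^{b,\alpha}$ be obtained from $\eta$ by replacing
$(\eta_x,\eta_y)$ with $(\alpha S_b,(1-\alpha)S_b)$. Write
$\nabla_bF=F(\eta^{b,\alpha})-F(\eta)$, $\beta=\eta_x/S_b$, and
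\[
L_bF=S_b^m\int q(\beta,\alpha)\,\nabla_bF\,\pi(d\alpha),\qquad
\Gamma_bF=\frac{S_b^m}2\int q(\beta,\alpha)\,(\nabla_bF)^2\,\pi(d\alpha).
\]
We assume that, for some $q_0>0$ and $p>1$,
\begin{equation}\label{hq}
q(\beta,\alpha)=q(\alpha,\beta)=q(1-\beta,1-\alpha)\ge q_0,\qquad
\sup_\beta\int q(\beta,\alpha)^p\,\pi(d\alpha)<\infty .
\end{equation}

The models of \cite{gg1,gg2} have $m=1/2$. Let $r_-\le r_+$ be the two
numbers $\alpha\wedge\beta$ and $1-(\alpha\vee\beta)$, and let
$\mathbf K$ be the complete elliptic integral of the first kind. Up to
constant factors, the kernels for disks ($\gamma=1$) and for spheres
($\gamma=3/2$) are
\[
q=\frac{\mathbf K(\sqrt{r_-/r_+})}{\sqrt{r_+}},\qquad
q=\sqrt{\frac{r_-}{\alpha(1-\alpha)\beta(1-\beta)}} .
\]
Both satisfy \eqref{hq} with $p=3/2$, since $\mathbf K$ is bounded
below and has a logarithmic singularity.

Let $\nu_T$ be the law proportional to $v^{\gamma-1}e^{-v/T}dv$. The
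same symbol denotes its products, and $\nu=\nu_1$. For a profile
$\Theta$, $\nu_\Theta$ is the product measure on
$(0,\infty)^{\Lambda_N}$ with temperatures $\Theta_x=\Theta(x/N)$. Set
$c_r=\nu[\eta_0^r]$.

The baths have temperatures $T_0(t),T_1(t)$, positive functions of
class $C^1$. For $x\in\partial_a\Lambda_N$, $R_x$ is the generator
which at rate one replaces $\eta_x$ by an independent sample of
$\nu_{T_a(t)}$. Given $\ell_N\ge1$, we consider the process with
generator
\[
\ell_NN^2\Big\{\sum_{b\subset\Lambda_N}L_b
+\sum_{x\in\partial_0\Lambda_N\cup\partial_1\Lambda_N}R_x\Big\}.
\]
Its law at time $t$ is $\mu^N_t$, and $E$ is the corresponding
expectation. The mean heat received from bath $a$ is
\[
Q_a(t)=\ell_NN^2\int_0^t\sum_{x\in\partial_a\Lambda_N}
\{\gamma T_a(s)-E[\eta_x(s)]\}\,ds .
\]

To define the conductivity we work on $\bb Z^d$, with translations
$\tau_x$ and bonds $b_i=\{0,e_i\}$. Let $\|\xi\|_b^2=\nu[\Gamma_b\xi]$.
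A \emph{form} is a vector $\omega=(\omega_1,\dots,\omega_d)$ of
functions with $\|\omega\|^2=\sum_i\|\omega_i\|_{b_i}^2<\infty$. Modulo
those of norm zero, forms make up a Hilbert space $\bb H$. Define
\[
\mf l^j_i=\delta_{ij}\,\eta_{e_i},\qquad (dF)_i=\sum_x\tau_xF ,
\]
where $F$ is local and only the terms depending on $\eta_0$ or
$\eta_{e_i}$ are kept. Let $\bb H_0$ be the closure of the forms $dF$
with $F$ bounded, and let $\mf h^j$ be the projection of $\mf l^j$ on
$\bb H_0^\perp$. By the symmetries of the lattice,
\begin{equation}\label{kappa}
\langle\mf h^i,\mf h^j\rangle=\kappa\,\delta_{ij},\qquad
\kappa=\inf_F\|\mf l^1+dF\|^2 .
\end{equation}
Lemma \ref{l-chi} shows that $\kappa>0$.

\subsection{Transformations}

Let $\Theta\in C^{1,2}(\bb R_+\times\overline\Omega)$ be a positive
solution of \eqref{heat} equal to $T_a(t)$ on $\{u_1=a\}$. It exists
for smooth, positive and compatible data \cite{lsu}. Denote relative
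entropy by $H$.

\begin{theorem}\label{t1}
Let $\ell_N=1$. If $H(\mu^N_0|\nu_{\Theta(0)})=o(N^d)$, then
$H(\mu^N_t|\nu_{\Theta(t)})=o(N^d)$ for every $t>0$.
\end{theorem}

The entropy inequality then gives the hydrodynamic limit in its usual
form.

\begin{corollary}
In the setting of Theorem \ref{t1}, for every $t\ge0$ and
$\phi\in C(\overline\Omega)$,
\[
\lim_{N\to\infty}E\Big|\frac1{N^d}\sum_x\phi(x/N)\,\eta_x(t)
-\gamma\int_\Omega\phi(u)\,\Theta(t,u)\,du\Big|=0 .
\]
\end{corollary}

\subsection{Quasi-static transformations}

Now let $\Theta(t)$ be the stationary solution of \eqref{heat} for the
bath temperatures at time $t$, and let
$J(t)=-\kappa\Theta^m\partial_{u_1}\Theta$ be its current:
\begin{equation}\label{stat}
\Theta(t,u)^{m+1}=(1-u_1)T_0(t)^{m+1}+u_1T_1(t)^{m+1},\qquad
J=\kappa\,\frac{T_0^{m+1}-T_1^{m+1}}{m+1}.
\end{equation}

\begin{theorem}\label{t2}
Let $\ell_N\to\infty$ and $H(\mu^N_0|\nu_{\Theta(0)})=o(\ell_NN^d)$.
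For every $t>0$,
\begin{equation}\label{four}
\lim_{N\to\infty}\frac{Q_0(t)}{\ell_NN^d}
=-\lim_{N\to\infty}\frac{Q_1(t)}{\ell_NN^d}=\int_0^tJ(s)\,ds .
\end{equation}
Moreover, for every bounded continuous local function $\Psi$ and every
$\phi\in C(\overline\Omega)$,
\begin{equation}\label{le}
\lim_{N\to\infty}\int_0^tE\Big|\frac1{N^d}\sum_x\phi(x/N)\,\tau_x\Psi(\eta(s))
-\int_\Omega\phi(u)\,\nu_{\Theta(s,u)}[\Psi]\,du\Big|\,ds=0 .
\end{equation}
\end{theorem}

Here and below, sums run over the sites for which the summand is
defined. Since $\ell_N$ may grow arbitrarily fast, time can be sent to
infinity before $N$.

\begin{corollary}[Fourier's law]\label{c2}
Let $T_0,T_1>0$ be constant and $H(\mu^N_0|\nu_\Theta)<\infty$ for all
$N$. Let $j_N(t)$ be the mean heat received from the first bath during
the microscopic time interval $[0,t]$, divided by $tN^{d-1}$. Then
\[
\lim_{N\to\infty}\ \limsup_{t\to\infty}\
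\Big|N j_N(t)-\kappa\,\frac{T_0^{m+1}-T_1^{m+1}}{m+1}\Big|=0 .
\]
\end{corollary}

\section{Proof of the main results}

Both theorems follow from Theorem \ref{t3} below. Unless stated
otherwise, constants do not depend on $N$ and are locally uniform in
time.

Let $\lambda(d\eta)=\prod_x\eta_x^{\gamma-1}d\eta_x$. Let $f=f_t$ be the
density of $\mu^N_t$ with respect to $\lambda$, and $f_A$ that of its
marginal on $A$. Call $f$ \emph{regular} if
$C^{-1}e^{-CS}\le f\le Ce^{-S/C}$, where $S=S_{\Lambda_N}$ and $C$ may
depend on $N$. Exchanges preserve $S$. Hence, for $C$ and then $K$
large, $e^{Kt-S/C}$ is a supersolution and $e^{-Kt-CS}$ a subsolution
of the forward equation. Regularity is thus preserved in time. It
passes to marginals and justifies the differentiations below.

We may assume that $f_0$ is regular. Indeed, truncate
$d\mu^N_0/d\nu_{\Theta(0)}$ from above and below, and normalize. The
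resulting laws are regular, their entropies converge, and they converge
in total variation with weight $1+S$. For fixed $N$ this convergence
propagates in time, and relative entropy is lower semicontinuous.

For $b\subset A$ and $x\in A\cap\partial_a\Lambda_N$, the entropy
productions
\[
\sigma_b^A=-E[L_b\log f_A],\qquad
\sigma_x^A=-E\big[R_x\log(e^{\eta_x/T_a}f_A)\big]
\]
are nonnegative. We omit $A$ when $A=\Lambda_N$. Put
\[
\theta_x=\frac{E[\eta_x^m]}{c_m},\qquad
D_N=N^{2-d}\Big\{\sum_b\sigma_b+\sum_x\sigma_x\Big\},\qquad
M_N=N^{-d}\sum_x\theta_x ,
\]
and $\sigma_B=\sum_{b\subset B}\sigma_b$,
$\theta_B=\sum_{x\in B}\theta_x$.

A \emph{weight} is a function $G\ge0$ in
$C^1(\bb R_+\times\overline\Omega)$ which takes a constant value
$G_a(t)$ on each face. Let $\mc S_A=-E[\log f_A]$ and
$A(h)=\{x:G_x>h\}$, where $G_x=G(t,x/N)$. Define
\[
\mc S_G=\int_0^\infty\mc S_{A(h)}\,dh=\sum_xG_x\,s_x .
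\]
In the last sum the sites are ordered by decreasing $G$, ties being
broken by decreasing $\partial_tG$, and $s_x$ is the conditional
entropy of $\eta_x$ given the preceding sites. Say that a bond is
\emph{cut} by $A$ if exactly one of its ends lies in $A$. The function
$\mc S_G$ is locally Lipschitz in time, with right derivative
\begin{equation}\label{bal}
\frac{d}{dt}\mc S_G=\sum_x\partial_tG_x\,s_x+\ell_NN^d\,P_N(G)
+\sum_{a=0,1}\frac{G_a}{T_a}\,Q_a' ,
\end{equation}
where
\[
P_N(G)=N^{2-d}\int_0^\infty\Big\{\sum_{b\subset A(h)}\sigma_b^{A(h)}
+\sum_{x\in A(h)}\sigma_x^{A(h)}
-\sum_{b\text{ cut}}E[L_b\log f_{A(h)}]\Big\}\,dh .
\]
The second sum involves only sites of the faces, and the third one is
the entropy flux out of $A(h)$.

Given numbers $Z_N\ge1$, define measures on
$[0,t]\times\overline\Omega$ by
\[
w_N=\frac{1}{Z_NN^d}\sum_x\theta_x(s)\,ds\,\delta_{x/N},\qquad
g_{N,i}=\frac{N}{Z_NN^d}\sum_x(\theta_{x+e_i}-\theta_x)(s)\,ds\,\delta_{x/N}.
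\]
They play the roles of $T^m$ and $\nabla T^m$.

\begin{theorem}[Local Clausius inequality]\label{t3}
\textup{(a)} For every weight $G$,
\[
P_N(G)\ge(\min G)\,D_N-C\|\nabla G\|_\infty\sqrt{D_NM_N}.
\]
\textup{(b)} Assume that $\int_0^t(D_N+M_N)\,ds\le CZ_N$ and that
$1/Z_N\to z$. Then $w_N$ and $g_N$ have bounded total variation. Along
any subsequence on which they converge weakly, the limits satisfy
\begin{equation}\label{ibp}
\int Y\cdot dg=-\int\dv Y\,dw
+z\int_0^t\!\int_{\partial\Omega}T_{u_1}(s)^m\,Y\cdot n
\end{equation}
for vector fields $Y$ of class $C^{0,1}$, $n$ being the outer normal.
Furthermore, for every weight $G$ and continuous vector field $U$,
\begin{equation}\label{lci}
\liminf_N\frac1{Z_N}\int_0^tP_N(G)\,ds\ge
\kappa\int G\Big\{\frac2m\,U\cdot dg-|U|^2dw\Big\}
-\frac\kappa m\int\nabla G\cdot dg .
\end{equation}
\end{theorem}

We call \emph{test function} a bounded local function $\xi$ such that
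$\xi(c\eta)=\xi(\eta)$ for all $c>0$, and denote by $\mc T$ the space
of test functions.

\begin{proof}[Proof of Theorem \ref{t3}]
We rely on Sections \ref{s-ent}--\ref{s-dif}.

\smallskip\noindent{\bf Step 1: A priori bounds.} For $h<\min G$ we
have $A(h)=\Lambda_N$. By Lemmas \ref{l-cs} and \ref{l-tail}, for every
cut bond,
\begin{equation}\label{crude}
E[L_b\log f_A]\le C\sqrt{\sigma_b\theta_b}.
\end{equation}
The levels $h$ at which a given bond is cut form an interval of length
at most $\|\nabla G\|_\infty/N$. Schwarz's inequality gives (a).

By Lemma \ref{l-mom}, the total variation of $g_N$ is at most
$CZ_N^{-1}\int_0^t\sqrt{D_NM_N}\,ds$. The same lemma identifies the
boundary terms in a summation by parts, which proves \eqref{ibp}. It
also shows that each slice $\{x_1=j\}$ has $w_N$-mass $O(1/N)$. By
Schwarz's inequality, sites within a bounded distance of the faces
therefore contribute $o(1)$ to the flux terms below, and we disregard
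them.

\smallskip\noindent{\bf Step 2: Entropy production.} By Lemma
\ref{l-dense} there are forms $\xi^j\in\mc T^d$ with
$\|\xi^j-\mf h^j\|\le\varepsilon$. For $b=x+b_i$ put
$\zeta_b=-\sum_jU_j(s,x/N)\,\tau_x\xi^j_i$. If $A$ contains $b$ and the
support of $\zeta_b$, Lemma \ref{l-cs} gives
\begin{equation}\label{dual}
N^2\sigma_b^A\ge2N\,E[L_b\zeta_b]-E[\Gamma_b\zeta_b].
\end{equation}
The levels $h$ for which $A(h)$ has this property form an interval of
length $G_x+O(1/N)$. Integrate \eqref{dual} over these levels and over
time, sum over $b$, and divide by $Z_NN^d$. Apply Proposition
\ref{p-cur} to the first term and \eqref{hom} to the second. Letting
$N\to\infty$ and then $\varepsilon\to0$, we obtain by \eqref{kappa} the
first integral in \eqref{lci}. The terms $\sigma_x^A$ are nonnegative
and are dropped.

\smallskip\noindent{\bf Step 3: Entropy flux.} Fix $i$ and
$\varepsilon>0$, and take $k$, $I$, $\xi$ from Lemma \ref{l-flux}.
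Consider a bond $b=x+b_i$ at which $\partial_{u_i}G<-\delta$. For large
$N$, $G$ is strictly decreasing along $x+I$. So whenever $A=A(h)$ cuts
$b$, it meets $x+I$ as required in Lemma \ref{l-flux}. That lemma and
Lemma \ref{l-cs} give
\[
E[L_b\log f_A]\le E[L_b\tau_x\xi]
+\sqrt{2\sigma_b}\,\big(\varepsilon\theta_b+C_\varepsilon\sigma_{x+I}\big)^{1/2}.
\]
The levels in question form an interval of length
$N^{-1}\{|\partial_{u_i}G|+o(1)\}$. After summation the last term
contributes at most $C\sqrt\varepsilon+o(1)$. The bonds with
$|\partial_{u_i}G|\le\delta$ contribute at most $C_\varepsilon\delta$,
by \eqref{crude} and Lemma \ref{l-cs}. We let $\delta\to0$ after
$N\to\infty$.

Now $\xi$ is within $\varepsilon$ of $-\eta_0$ in $\|\cdot\|_{b_i}$,
and $\nabla_{b_i}(-\eta_0)=\nabla_{b_i}\mf l^i_i$. By Proposition
\ref{p-cur}, the bonds where $G$ decreases add at least
$(\kappa/m)\int(\partial_{u_i}G)_-\,dg_i-C\sqrt\varepsilon$ to the left
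side of \eqref{lci}. Where $G$ increases we use the reflection of
$\xi$, which is close to $-\mf l^i_i$, and obtain
$-(\kappa/m)\int(\partial_{u_i}G)_+\,dg_i-C\sqrt\varepsilon$. Summing
over $i$ and letting $\varepsilon\to0$ gives the last term of
\eqref{lci}.
\end{proof}

We record three consequences. In them $\Theta$ is the profile of either
theorem and $V=\nabla\log\Theta$.

First, use the order associated with the weight $\Theta$, and let $H_x$
be the mean relative entropy, with respect to $\nu_{\Theta_x}$, of the
conditional law of $\eta_x$ given the preceding sites. Then
\begin{equation}\label{Hx}
H_x=-s_x+E[\eta_x]/\Theta_x+\gamma\log\Theta_x+\text{const}\ge0,\qquad
\sum_xH_x=H(\mu^N_t|\nu_{\Theta(t)}).
\end{equation}
So $\mc H=\sum_x\Theta_xH_x$ is comparable to
$H(\mu^N_t|\nu_{\Theta(t)})$. The entropy inequality gives
\begin{equation}\label{en}
\sum_{x\in A}E[\eta_x]\le C(\mc H+|A|),\qquad A\subset\Lambda_N .
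\end{equation}
The energy enters $\mc H$ through its total, whose derivative is
$Q_0'+Q_1'$. This cancels the last term of \eqref{bal} for $G=\Theta$,
and we find
\begin{equation}\label{dH}
\frac{d\mc H}{dt}=\sum_x\partial_t\Theta_x
\Big\{H_x-\frac{E[\eta_x]}{\Theta_x}+\gamma\Big\}
-\ell_NN^dP_N(\Theta).
\end{equation}

Second, in the setting of Theorem \ref{t3}(b) let $\rho=g/m-Vw$.
Applying \eqref{ibp} to $\Theta^{-m}Y$ gives
\begin{equation}\label{rho}
m\int\Theta^{-m}\,Y\cdot d\rho
=-\int\dv Y\,\big\{\Theta^{-m}dw-z\,du\,ds\big\}.
\end{equation}

Third, if $G$ is $\Theta$ times a positive function of time, then
$\nabla G=GV$, and \eqref{lci} with $U=V+W$ becomes
\begin{equation}\label{lci2}
\liminf_N\frac1{Z_N}\int_0^tP_N(G)\,ds\ge
\kappa\int G\big\{(V+2W)\cdot d\rho-|W|^2dw\big\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
As $m\le1$, \eqref{en} gives $M_N\le C(1+N^{-d}\mc H)$. By \eqref{dH}
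and Theorem \ref{t3}(a),
\[
\frac{d\mc H}{dt}+cN^dD_N\le C(\mc H+N^d).
\]
Hence $N^{-d}\mc H$, $M_N$ and $\int_0^tD_N\,ds$ are bounded, and
Theorem \ref{t3}(b) applies with $Z_N=1$. Take $G=\Theta$ and $W=0$ in
\eqref{lci2}, and take $Y=\Theta^m\nabla\Theta$ in \eqref{rho}. Since
$\kappa\dv Y=\gamma\partial_t\Theta$, every subsequence has a further
subsequence along which
\[
\liminf_N\int_0^tP_N(\Theta)\,ds\ge
-\frac\gamma m\int\partial_s\Theta\,\{\Theta^{-m}dw-du\,ds\}.
\]
Inserting this in \eqref{dH},
\begin{align*}
\mc H(t)\le{}& C\int_0^t\mc H\,ds+o(N^d)\\
&+\gamma\int_0^t\sum_x\partial_s\Theta_x
\Big\{\frac1m\Big(\frac{\theta_x}{\Theta_x^m}-1\Big)
-\Big(\frac{E[\eta_x]}{\gamma\Theta_x}-1\Big)\Big\}\,ds .
\end{align*}

Cover $\Lambda_N$, up to $O(kN^{d-1})$ sites, by disjoint cubes $B$ of
side $k$. By \eqref{en} the remaining sites contribute at most
$C\mc H+o(N^d)$ to the sum. On each cube, replace $\Theta$ and
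$\partial_s\Theta$ by their values at one site, the former being
denoted by $\Theta_B$. By \eqref{hom}, and since
$\nu[\hat T_B^m]\to1$, we may also replace $\theta_x$ by
$E[\hat T_B^m]$. The total error is $(\varepsilon_k+o(1))N^d$, where
$\varepsilon_k\to0$. Let $\Phi(y)=y-1-\log y$. As $m\le1$,
\[
|(y^m-1)/m-(y-1)|\le C\,\Phi(y),\qquad y>0 .
\]
It remains to bound $\sum_B|B|\,E[\Phi(\hat T_B/\Theta_B)]$.

Under $\nu$ the density of $\hat T_B$ is proportional to
$y^{-1}e^{-\gamma|B|\Phi(y)}$. By Laplace's method,
$\nu[\exp\{\gamma|B|\Phi(\hat T_B)/2\}]$ is bounded uniformly in $k$.
The entropy inequality on each cube, and superadditivity of relative
entropy with respect to a product measure, bound the sum by
$C\mc H+Ck^{-d}N^d+o(N^d)$.

Let $N\to\infty$ and then $k\to\infty$. The bounded function
$\overline{\mc H}(t)=\limsup_NN^{-d}\mc H(t)$ satisfies
$\overline{\mc H}(t)\le C\int_0^t\overline{\mc H}(s)\,ds$, and so
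vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By \eqref{dH} and \eqref{en} there is a constant $C_1$ such that, with
$G=e^{-C_1s}\Theta$,
\begin{equation}\label{qs}
\frac{e^{-C_1t}\,\mc H(t)}{\ell_NN^d}+\int_0^tP_N(G)\,ds
\le\frac{\mc H(0)+CN^d}{\ell_NN^d}=o(1).
\end{equation}

\smallskip\noindent{\bf Step 1: The mean profile.} Let
$Z_N=1+\int_0^tM_N\,ds$. By \eqref{qs} and Theorem \ref{t3}(a),
$\int_0^tD_N\,ds\le CZ_N$. Pass to a subsequence as in Theorem
\ref{t3}(b). The field $Y=e^{-C_1s}\Theta^m\nabla\Theta$ is divergence
free, so $\int G\,V\cdot d\rho=0$ by \eqref{rho}. Then \eqref{lci2} and
\eqref{qs} give
\[
\int G\{2W\cdot d\rho-|W|^2dw\}\le0\quad\text{for all }W .
\]
Scaling $W$ shows that $\rho=0$. Every smooth function on
$\overline\Omega$ is a divergence, so \eqref{rho} yields
$dw=z\,\Theta^m\,du\,ds$. The mass of $w$ is $1-z$ by the choice of
$Z_N$. Therefore $z>0$.

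This proves that $\int_0^t(D_N+M_N)\,ds$ is bounded. From now on we
normalize with $Z_N=1$. Then, along the full sequence,
\begin{equation}\label{wg}
dw=\Theta^m\,du\,ds,\qquad dg=m\,\Theta^mV\,du\,ds .
\end{equation}
By \eqref{qs} and \eqref{lci2}, $\mc H(t)/(\ell_NN^d)\to0$ for every
$t$. By \eqref{qs} and Theorem \ref{t3}(a), this ratio is bounded on
compact time intervals.

\smallskip\noindent{\bf Step 2: The heat current.} Formula \eqref{Hx}
holds for any order of the sites, so $\sum_x|s_x|\le C(\mc H+N^d)$.
Integrate \eqref{bal} with the weight $(1-u_1)\Theta$ and divide by
$\ell_NN^d$. The terms containing $s_x$ vanish in the limit. By
\eqref{lci} with $U=V$ and \eqref{wg},
\[
\limsup_N\frac{Q_0(t)}{\ell_NN^d}\le
\kappa\int_0^t\!\!\int_\Omega\Theta^m\nabla\Theta\cdot\nabla(1-u_1)\,du\,ds
=\int_0^tJ\,ds .
\]
The weight $u_1\Theta$ gives in the same way
$\limsup_NQ_1(t)/(\ell_NN^d)\le-\int_0^tJ\,ds$. The sum $Q_0+Q_1$ is
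the change of the mean energy, which is $o(\ell_NN^d)$ by \eqref{en}.
This proves \eqref{four}.

\smallskip\noindent{\bf Step 3: Local equilibrium.} We identify a
second moment of the local temperature. Let $r=m/2$, and define
$\tilde w_N,\tilde g_N$ like $w_N,g_N$, with $E[\eta_x^r]/c_r$ in place
of $\theta_x$. The function $\chi_i^r$ of Lemma \ref{l-chi} has bounded
$\Gamma_{b_i}\chi_i^r$, so $\tilde g_N$ has bounded variation by Lemma
\ref{l-cs}. By Lemma \ref{l-mom}, limit points $\tilde w,\tilde g$
satisfy \eqref{ibp} with $r$ in place of $m$ and $z=1$.

Repeat the proof of \eqref{lci} with $U=V$, using
$\zeta_b-W_i\tau_x\chi_i^r$ in \eqref{dual}. This produces three new
terms. The first is $-2NW_iE[L_b\tau_x\chi^r_i]$, which is expressed by
$\tilde g_N$. The second is the cross term in $\Gamma_b$, which is
homogeneous of degree $r$ and is computed by \eqref{homr} and
\eqref{pair}. The third is at least $-CW_i^2$. The old terms add up to
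zero by Step 1, so \eqref{qs} gives
\[
2c_r\int G\,W\cdot(d\tilde g-rV\,d\tilde w)
-C\int G|W|^2\,du\,ds\le0\quad\text{for all }W .
\]
Hence $\tilde g=rV\tilde w$ and, as in Step 1,
$d\tilde w=\Theta^r\,du\,ds$.

Let $B$ be a cube. Expanding the square and using \eqref{hom} and
\eqref{homr},
\[
\frac1{N^d}\int_0^t\sum_xE\big[(\hat T_{x+B}^r-\Theta_x^r)^2\big]ds
\ \longrightarrow\ \nu\big[(\hat T_B^r-1)^2\big]
\int_0^t\!\!\int_\Omega\Theta^m\,du\,ds .
\]
The limit tends to zero as $B$ grows, so the block temperature is close
to $\Theta$ in probability, on average over $(s,x)$. Where the block
temperature is bounded below, Lemma \ref{l-ob} allows us to replace the
law on $x+B$ by a mixture of the measures $\nu$ conditioned on
$S_{x+B}$. Each of these is the law of $T\eta/\hat T_B$ under $\nu$,
for some $T$. By the law of large numbers, the block average of $\Psi$
is then close to $\nu_\Theta[\Psi]$ in probability. This proves
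\eqref{le}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
If the claim failed, it would fail along a subsequence of times $t_N$
so large that $\ell_N=t_N/N^2$ satisfies the hypotheses of Theorem
\ref{t2}. This contradicts \eqref{four} with $t=1$.
\end{proof}

\section{Entropy estimates}\label{s-ent}

In this section $\mu=f\lambda$ is any regular law. The measure
$\mf m_b=S_b^m\,q\,\lambda(d\eta)\pi(d\alpha)$ is invariant under the
interchange of $\eta$ and $\eta^{b,\alpha}$. Write
$f'=f(\eta^{b,\alpha})$ and $\mf a_b=f\,\mf m_b$. The mass of $\mf a_b$
is at most $C\theta_b$, and
\begin{equation}\label{sig}
\sigma_b=\frac12\int(f'-f)\log\frac{f'}f\,d\mf m_b
\ge2\int\big(\sqrt{f'}-\sqrt f\,\big)^2d\mf m_b .
\end{equation}

\begin{lemma}\label{l-cs}
If $b\subset A$ and $\xi$ depends only on the sites of $A$, then
$E[L_b\xi]^2\le\sigma_b^A\,E[\Gamma_b\xi]$. For any $\xi$ such that
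$\nabla_b\xi\in L^1(\mf a_b)$,
\[
E[L_b\xi]\le\sqrt{2\sigma_b}\ \|(\nabla_b\xi)_+\|_{L^2(\mf a_b)} .
\]
\end{lemma}

\begin{proof}
For the first bound we may replace $f$ by $f_A$. Write
$E[L_b\xi]=\frac12\int(f-f')\nabla_b\xi\,d\mf m_b$, and use Schwarz's
inequality and $(f'-f)\log(f'/f)\ge2(f'-f)^2/(f'+f)$. For the second,
antisymmetry gives $E[L_b\xi]=\int(f-f')(\nabla_b\xi)_+\,d\mf m_b$.
Since $f-f'\le2\sqrt f\,|\sqrt f-\sqrt{f'}|$, the bound follows from
\eqref{sig}.
\end{proof}

Let $B$ be a box or a segment. Under $\nu$ the vector
$(\eta_x/S_B)_{x\in B}$ has a Dirichlet law and is independent of
$S_B$. Let $E_B$ be the average over this vector, $\Var_B$ the
corresponding variance, and $\bar\mu=(E_Bf)\lambda$. Sasada
\cite[Theorem 1]{s1} proved that, for $q\equiv1$, the exchange process
on a path of $n$ sites with total energy $S$ has spectral gap at least
$c\,(S/n)^mn^{-2}$. As $q\ge q_0$ and $B$ contains a path through all
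its sites,
\begin{equation}\label{gap}
S_B^m\,\Var_B(F)\le C_B\sum_{b\subset B}E_B[\Gamma_bF].
\end{equation}
The size of $C_B$ plays no role.

\begin{lemma}\label{l-ob}
We have $\int S_B^m\,d|\mu-\bar\mu|\le C_B\sqrt{\sigma_B\theta_B}$. If
$\Psi$ depends only on the sites of $B$, is homogeneous of degree $m$
and is bounded by $CS_B^m$, then for $x\in B$
\begin{equation}\label{hom}
\big|E[\Psi]-\nu[\Psi]\,\theta_x\big|\le C_{B,\Psi}\sqrt{\sigma_B\theta_B}.
\end{equation}
If instead $\Psi$ is homogeneous of degree $r=m/2$ and bounded by
$CS_B^r$, then
\begin{equation}\label{homr}
\big|E[\Psi]-\nu[\Psi]\,E[\eta_x^r]/c_r\big|
\le C_{B,\Psi}(\sigma_B\theta_B)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
We have $E_B|f-E_Bf|\le4\{\Var_B(\sqrt f)\,E_Bf\}^{1/2}$. The first
claim follows from \eqref{gap}, \eqref{sig} and Schwarz's inequality.
By homogeneity, $\bar\mu[\Psi]=\nu[\Psi]\,E[S_B^m]/\nu[S_B^m]$.
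Comparing with the case $\Psi=\eta_x^m$ gives \eqref{hom}. The proof of
\eqref{homr} is the same, since
$(\int S_B^r\,d|\mu-\bar\mu|)^2\le2\int S_B^m\,d|\mu-\bar\mu|$.
\end{proof}

\begin{lemma}\label{l-mom}
For a bond $b=\{x,y\}$,
$|\theta_x-\theta_y|\le C\sqrt{\sigma_b\theta_b}$. For
$x\in\partial_a\Lambda_N$ and $r\in\{m,m/2\}$,
$|E[\eta_x^r]-c_rT_a^r|\le C(\sqrt{\sigma_x}+\sigma_x)$. For every $j$,
\[
N^{1-d}\sum_{x:\,x_1=j}\theta_x\le C(1+D_N).
\]
\end{lemma}

\begin{proof}
The first bound is \eqref{hom} with $B=b$ and $\Psi=\eta_y^m$. Let
$\mu'$ be obtained from $\mu$ by resampling $\eta_x$ from $\nu_{T_a}$.
Then $\sigma_x=H(\mu|\mu')+H(\mu'|\mu)$, which dominates the relative
entropy of the law of $\eta_x$ with respect to $\nu_{T_a}$. As
$\eta_x^r$ has an exponential moment under $\nu_{T_a}$, the entropy
inequality gives the second bound. The first bound implies
$|\sqrt{\theta_x}-\sqrt{\theta_y}|\le C\sqrt{\sigma_b}$. Sum this along
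the line joining $x$ to a face, square, and average over the lines.
\end{proof}

The next two lemmas concern a bond $b=\{x,y\}$ with $x\in A$ and
$y\notin A$. Put
\[
X=\nabla_b\log f_A .
\]
Only the positive part of $X$ has to be estimated, by Lemma \ref{l-cs}.
The first estimate uses no entropy production.

\begin{lemma}\label{l-tail}
There are constants $c,C>0$, independent of $f$ and $A$, such that
$\mf a_b(X>h)\le Ce^{-ch}\theta_b$ for all $h\ge0$.
\end{lemma}

\begin{proof}
By symmetry suppose that $\eta_x$ receives the fraction $\alpha$. Let
$\mf a^0=S_b^m\,\mu\otimes\pi$. Condition on the sites of
$A\setminus\{x\}$, and let $\psi$ be the conditional density of
$\eta_x$ with respect to $v^{\gamma-1}dv$. Then
$e^X=\psi(v')/\psi(v)$, where $v=\eta_x$ and $v'=\alpha S_b$.

Since $\gamma\ge1$, we have
$S_b^m\,\pi(d\alpha)\le CS_b^{m-\gamma}\,v'^{\gamma-1}dv'$. On
$\{\alpha\ge\delta\}$ we have $v'\le S_b$ and $v\le S_b\le v'/\delta$.
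As $m\le\gamma$, the conditional value of
$\int_{\{\alpha\ge\delta\}}e^X\,d\mf a^0$ is at most
\[
C\int_0^\infty\psi(v')\,v'^{\,m-1}\int_0^{v'/\delta}v^{\gamma-1}dv\,dv'
\le C\delta^{-\gamma}\int_0^\infty v'^{\,m}\,\psi(v')\,v'^{\gamma-1}dv' .
\]
Averaging over the conditioning,
$\int_{\{\alpha\ge\delta\}}e^X\,d\mf a^0\le C\delta^{-\gamma}\theta_x$.
Also $\mf a^0(\alpha<\delta)\le C\delta^\gamma\theta_b$. Taking
$\delta^\gamma=e^{-h/2}$ gives $\mf a^0(X>h)\le Ce^{-h/2}\theta_b$.
Finally $\mf a_b=q\,\mf a^0$ and $\int q^p\,d\mf a^0\le C\theta_b$, so
H\"older's inequality concludes the proof.
\end{proof}

The second estimate says that the entropy carried by a collision is the
energy exchanged divided by the local temperature.

\begin{lemma}\label{l-flux}
Let $b=b_i$, $I=\{je_i:|j|\le k\}$, and
\[
\hat T=\frac1{\gamma k}\sum_{j=1}^k\eta_{-je_i},\qquad
\xi=-\min\{\eta_0/\hat T,K\}\in\mc T .
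\]
For every $\varepsilon>0$ there are $K$, $k$ and $C_\varepsilon$ such
that $\|\xi+\eta_0\|_b\le\varepsilon$ and
\[
\int(X-\nabla_b\xi)_+^2\,d\mf a_b\le
\varepsilon\,\theta_b+C_\varepsilon\,\sigma_I
\]
for every regular $f$ and every $A$ with
$A\cap I=\{je_i:-k\le j\le0\}$. The same holds for the translates and
reflections of this configuration.
\end{lemma}

\begin{proof}
The first property holds for $K$ and then $k$ large, by the law of
large numbers. Since $|\nabla_b\xi|\le K$, Lemma \ref{l-tail} gives
\begin{equation}\label{m4}
\int(X-\nabla_b\xi)_+^4\,d\mf a_b\le CK^4\theta_b\qquad(K\ge1).
\end{equation}
Fix $\delta>0$. If $\sigma_I>\delta\theta_I$, then
$\theta_b\le\sigma_I/\delta$ and the claim follows from \eqref{m4}. So
assume $\sigma_I\le\delta\theta_I$. Below, $o(1)$ is a quantity which
vanishes as $\delta\to0$ and then $k\to\infty$, for fixed $K$ and
uniformly in $f$ and $A$. By Lemma \ref{l-ob},
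$\theta_y=(1+o(1))\theta_0$ for $y\in I$, and
$\int S_I^m\,d|\mu-\bar\mu|=o(1)\theta_b$.

Let $Z$ be the configuration on $A\setminus\{0\}$. Note that $\hat T$
is a function of $Z$. Let $\mu^*$ be the law of
$(Z,\eta_0,\eta_{e_i})$ under which $Z$ has its $\mu$-law and, given
$Z$, the other two variables are independent with law $\nu_{\hat T}$.
We claim that, for the marginals on these variables,
\begin{equation}\label{tv}
\int\hat T^m\,d|\mu-\mu^*|=o(1)\,\theta_b .
\end{equation}
The map $\mu\mapsto\mu^*$ is linear and contracts this weighted norm,
so it suffices to treat $\bar\mu$. Condition on the exterior of $I$, on
$S_I$, and on $\eta_{-je_i}$, $1\le j\le k$. Then
$(\eta_0,\eta_{e_i})$ is $S_I-\gamma k\hat T$ times two coordinates of
a Dirichlet vector of size $k+1$. The total variation distance
$\Delta_k$ between this law and $\nu_{\hat T}^{\otimes2}$ is a
bounded, scale invariant function on $I$. Under $\nu$,
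$(S_I-\gamma k\hat T)/(\gamma k\hat T)\to1$, so $\Delta_k\to0$ in
probability by Scheff\'e's lemma. Hence
\[
\bar\mu[\hat T^m\Delta_k]=(\nu[\hat T^m\Delta_k]+o(1))\,\theta_0
=o(1)\,\theta_b ,
\]
which proves \eqref{tv}.

Put $v=\eta_0/\hat T$ and $v'=\alpha S_b/\hat T$. Let $\psi_Z$ be the
density, with respect to $\nu$, of the $\mu$-law of $v$ given $Z$. Then
\[
X+v'-v=\log\psi_Z(v')-\log\psi_Z(v).
\]
By \eqref{tv}, $\int\hat T^m|\psi_Z(v)-1|\,d\mu^*=o(1)\theta_b$. Under
$\mu^*\otimes\pi$, both $v$ and $v'$ have law $\nu$ given $Z$. Thus
$X+v'-v$ tends to zero in measure for
$\theta_b^{-1}\hat T^m\mu^*\otimes\pi$. By \eqref{tv}, the same is true
for $\theta_b^{-1}\hat T^m\mu\otimes\pi$.

On the event $\mc G=\{S_b\le K\hat T\}$ we have $\nabla_b\xi=v-v'$, and
$\mf a_b$ has density at most $K^mq$ with respect to
$\hat T^m\mu\otimes\pi$. By \eqref{hq} and \eqref{m4},
\[
\int_{\mc G}(X-\nabla_b\xi)_+^2\,d\mf a_b=o(1)\,\theta_b .
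\]
On the complement, \eqref{hom} gives
\[
\mf a_b(\mc G^c)\le C\big\{\nu[S_b^m;\,S_b>K\hat T]+o(1)\big\}\theta_b
\le C\{e^{-K/2}+o(1)\}\theta_b .
\]
By \eqref{m4} and Schwarz's inequality, the integral over $\mc G^c$ is
at most $\{CK^2e^{-K/4}+o(1)\}\theta_b$. Choose $K$, then $k$, then
$\delta$.
\end{proof}

\section{The local currents}

We keep the hypotheses of Theorem \ref{t3}(b), and work along a
subsequence on which $w_N\to w$ and $g_N\to g$. For $\xi\in\mc T$ and
$\phi$ continuous on $[0,t]\times\overline\Omega$, let
\[
J_N^i(\phi,\xi)=\frac N{Z_NN^d}\int_0^t\sum_x\phi(s,x/N)\,
E[\tau_xL_{b_i}\xi]\,ds .
\]

\begin{proposition}\label{p-cur}
For all such $\phi$ and $\xi$,
\[
\lim_NJ_N^i(\phi,\xi)=-\frac1m\sum_j\langle\mf h_i^j,\xi\rangle_{b_i}
\int\phi\,dg_j .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l-cs}, Schwarz's inequality and \eqref{hom},
\begin{equation}\label{Jb}
\limsup_N|J_N^i(\phi,\xi)|^2\le C\,\|\xi\|_{b_i}^2\int\phi^2\,dw .
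\end{equation}
It is therefore enough to consider a nonnegative $\phi$ of class $C^1$.
By \eqref{Jb}, Lemma \ref{l-dense} and a diagonal argument, we may
assume that there is $\omega\in\bb H$ such that
$J_N^i(\phi,\xi)\to\langle\omega_i,\xi\rangle_{b_i}$ for all $i$ and
all $\xi\in\mc T$. We identify $\omega$.

\smallskip\noindent{\bf Step 1: $\omega$ is orthogonal to $\bb H_0$.}
Let $F\in\mc T$ and $F_N=\sum_x\phi(s,x/N)\tau_xF$, the sum being over
the translates which do not meet the faces. Since $F_N$ and
$\partial_sF_N$ are $O(N^d)$, Dynkin's formula gives
\[
\frac N{Z_NN^d}\int_0^t\sum_bE[L_bF_N]\,ds=O(1/N).
\]
For $b=x+b_i$ away from the faces,
$\nabla_bF_N=\phi(s,x/N)\nabla_b\tau_x(dF)_i+O(1/N)$. The errors, and
the bonds near the faces, are negligible by Lemmas \ref{l-cs} and
\ref{l-mom}. Hence $\langle\omega,dF\rangle=0$, and
$\omega\perp\bb H_0$ by Lemma \ref{l-dense}.

\smallskip\noindent{\bf Step 2: $\omega$ is closed} in the sense of
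Section \ref{s-dif}. Fix a cube $B$. Let $\mu_{N,B}$ be the sum over
$x$ and integral over $s$ of the marginals of $\mu^N_s$ on $x+B$,
translated to $B$, with weights $\phi(s,x/N)/(Z_NN^d)$. Let $\bar f_N$
be the density, with respect to the Dirichlet law, of the image of
$S_B^m\mu_{N,B}$ under $\eta\mapsto\eta/S_B$. Its integral is bounded.

The rates are homogeneous of degree $m$. The squared Hellinger distance
in \eqref{sig} is subadditive and decreases under mappings. Hence, on
the simplex $\{S_B=1\}$,
\[
\sum_{b\subset B}E_B\big[\Gamma_b\sqrt{\bar f_N}\,\big]\le C_B/N^2 .
\]
By \eqref{gap}, $\sqrt{\bar f_N}=a_N+\varphi_N/N$, with bounded
constants $a_N$ and with $\varphi_N$ bounded in $L^2$. Let
$b\subset B$, and let $\xi\in\mc T$ depend only on $B$. Then
\[
N\mu_{N,B}[L_b\xi]=NE_B[\bar f_NL_b\xi]
=2a_NE_B[\varphi_NL_b\xi]+N^{-1}E_B[\varphi_N^2L_b\xi].
\]
The last term vanishes, because $L_b\xi$ is bounded on the simplex. If
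$b=x+b_i$, the left side tends to
$\langle\tau_x\omega_i,\xi\rangle_b$. Take a weak limit of
$a_N\varphi_N$, and recall that $S_B$ is independent of $\eta/S_B$
under $\nu$. We obtain a scale invariant $F_B\in L^2(\nu)$, depending
only on $B$, such that
\[
\langle\tau_x\omega_i,\xi\rangle_b=\langle F_B,\xi\rangle_b
\]
for all such $b$ and $\xi$. So $F_B$ is the orthogonal projection of
$\tau_x\omega_i$ on the closure of the test functions of $B$. By Lemma
\ref{l-dense}, $\|F_B-\tau_x\omega_i\|_b\to0$ as $B\uparrow\bb Z^d$,
for every $b$.

\smallskip\noindent{\bf Step 3: The slope.} By Steps 1 and 2 and
Theorem \ref{t-closed}, $\omega=\sum_jp_j\mf h^j$ for some
$p\in\bb R^d$. The function $\chi_i^m$ of Lemma \ref{l-chi} is in
$\mc T$, and $J_N^i(\phi,\chi_i^m)=-c_m\int\phi\,dg_{N,i}$. By
\eqref{pair}, $mc_mp_i=-c_m\int\phi\,dg_i$.
\end{proof}

\section{The diffusion coefficient}\label{s-dif}

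All expectations in this section refer to $\nu$ on $\bb Z^d$. By
\eqref{hq},
\begin{equation}\label{eqv}
q_0\,\nu[S_b^m(\xi-E_b\xi)^2]\le\|\xi\|_b^2
\le C\,\nu[S_b^m(\xi-E_b\xi)^2].
\end{equation}
We may thus represent each component $\omega_i$ of a form by an element
of $L^2(S_{b_i}^m\nu)$ with $E_{b_i}\omega_i=0$.

\begin{lemma}\label{l-dense}
The space $\mc T^d$ is dense in $\bb H$, and the forms $dF$,
$F\in\mc T$, are dense in $\bb H_0$.
\end{lemma}

\begin{proof}
In both statements it suffices to approximate a smooth function $F$ of
the sites of a finite set $A$, with compact support in $(0,\infty)^A$.
Let $B\supset A$ be a centered cube of side $k$, and
$F_k(\eta)=F(\eta/\hat T_B)\in\mc T$. By bounded convergence,
$\|F_k-F\|_b\to0$ for each $b$. This proves the first claim.

If $b$ does not meet $A$, then $\nabla_bF_k=0$ unless $b$ is cut by
$B$. In that case
\[
|\nabla_bF_k|\le C|\nabla_b\log S_B|\le CS_b/S_{B\setminus b},
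\]
so that $\|F_k\|_b\le Ck^{-d}$. There are $O(k^{d-1})$ such bonds.
Hence $\|dF_k-dF\|\to0$.
\end{proof}

\begin{lemma}\label{l-chi}
For $r\in\{m,m/2\}$ there is a function $\chi_i^r$, equal to
$S_{b_i}^{r-m}$ times a bounded function of $\eta_0/S_{b_i}$, such that
$L_{b_i}\chi_i^r=\eta_0^r-\eta_{e_i}^r$. It satisfies
\begin{equation}\label{pair}
\langle\mf h_i^j,\chi_i^r\rangle_{b_i}=r\,c_r\,\delta_{ij}.
\end{equation}
In particular, $\kappa>0$.
\end{lemma}

\begin{proof}
On functions of $\beta$ we have $S_b^{-m}L_b=q_0(E_b-1)+L'$, where $L'$
is a bounded Markov generator preserving $\pi$. The function
$\beta^r-(1-\beta)^r$ is bounded and has mean zero. Applying
$-(q_0-L')^{-1}$ to it gives the required bounded function.

For local $F$ we have
$\langle F,\chi_i^r\rangle_{b_i}=-\nu[F(\eta_0^r-\eta_{e_i}^r)]$.
Summing over translates,
\[
\langle(dF)_i,\chi_i^r\rangle_{b_i}
=\sum_x\big\{\operatorname{Cov}(\tau_xF,\eta_{e_i}^r)
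-\operatorname{Cov}(\tau_xF,\eta_0^r)\big\}=0 .
\]
So the left side of \eqref{pair} equals
$\langle\mf l_i^j,\chi_i^r\rangle_{b_i}
=\delta_{ij}\operatorname{Cov}(\eta_0,\eta_0^r)=rc_r\delta_{ij}$.
\end{proof}

A form $\omega$ is \emph{closed} if there are local functions
$F_k\in L^2(\nu)$ such that $\|F_k-\tau_x\omega_i\|_{x+b_i}\to0$ for
all $x$ and $i$.

\begin{theorem}\label{t-closed}
Every closed form belongs to
$\bb H_0+\operatorname{span}\{\mf l^1,\dots,\mf l^d\}$.
\end{theorem}

\begin{proof}
Let $\mathsf L_k=L_k^{(\gamma-1)}$ be the Laguerre polynomials, which
are orthogonal for $\nu$. For a finitely supported
$\mathbf k:\bb Z^d\to\{0,1,\dots\}$ let
$\mathsf L_{\mathbf k}=\prod_x\mathsf L_{k_x}(\eta_x)$. Let $\Pi_n$ be
the projection of $L^2(\nu)$ on the closed span of the
$\mathsf L_{\mathbf k}$ with $\sum_xk_x=n$. The orthogonal projection
$E_b$ maps polynomials of degree at most $n$ to polynomials of degree
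at most $n$, so it commutes with $\Pi_n$. By the three-term recurrence,
$\nu[\eta_x\xi^2]\le(2n+\gamma)\nu[\xi^2]$ when $\xi=\Pi_n\xi$. Since
$S_b^m\le1+S_b$,
\begin{equation}\label{deg}
\nu[S_b^m\xi^2]\le C(n+1)\,\nu[\xi^2]\qquad\text{if }\xi=\Pi_n\xi .
\end{equation}

\smallskip\noindent{\bf Step 1: Reduction to a fixed degree.} The
semigroup $O_t=\sum_ne^{-nt}\Pi_n$ is Markov and $\nu$-symmetric. Under
it the coordinates are independent diffusions with generator
$v\partial_v^2+(\gamma-v)\partial_v$. The sum $S=S_b$ is a diffusion of
the same type with $2\gamma$ in place of $\gamma$. Its generator maps
$S^{-m}$ to
\[
m(m+1-2\gamma)S^{-m-1}+mS^{-m}\le mS^{-m}.
\]
Therefore $O_tS^{-m}\le e^{mt}S^{-m}$. Moreover $S$ at time $t$
stochastically dominates $1-e^{-t}$ times a Gamma$(2\gamma)$ variable,
so $O_tS^{-m}\le C_t$. From
$(O_t\xi)^2\le O_t(S^m\xi^2)\,O_t(S^{-m})$ we deduce
\[
\nu[S^m(O_t\xi)^2]\le e^{mt}\,\nu[S^m\xi^2],\qquad
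\nu[(O_t\xi)^2]\le C_t\,\nu[S^m\xi^2].
\]

Let $\omega$ be closed. By the first bound and the density of
polynomials, $O_t\omega\to\omega$ in $\bb H$ as $t\to0$. By the second
bound and \eqref{deg}, the series
$O_{2t}\omega=\sum_ne^{-nt}\,\Pi_nO_t\omega$ converges in $\bb H$. Also
\[
(1-E_{x+b_i})\,\Pi_nO_tF_k\longrightarrow\tau_x\Pi_nO_t\omega_i
\quad\text{in }L^2(\nu).
\]
It is thus enough to treat a form $\omega=\Pi_n\omega$ which is closed
in the unweighted norm. By \eqref{deg}, it is enough to approximate it,
within degree $n$, in that norm. If $n=0$ then $\omega=0$. If $n=1$
then $\omega_i$ is a multiple of $\eta_{e_i}-\eta_0$, and $\omega$ is a
combination of the $\mf l^j$.

\smallskip\noindent{\bf Step 2: Degree $n\ge2$.} To
$\xi=\sum\hat\xi(\mathbf k)\mathsf L_{\mathbf k}$ of degree $n$ we
associate the symmetric function
$\tilde\xi(x_1,\dots,x_n)=\hat\xi(\sum_j\delta_{x_j})$ on
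$(\bb Z^d)^n$. Let $\partial_{j,i}$ be the discrete derivative of such
a function when $x_j$ is moved by $e_i$. The addition formula
\[
L_l^{(2\gamma-1)}(v+v')=\sum_{k=0}^l\mathsf L_k(v)\,\mathsf L_{l-k}(v')
\]
shows that $E_b\xi=\xi$ if and only if $\hat\xi$ is unchanged when a
unit of $\mathbf k$ is moved across $b$. The classes of multi-indices
connected by such moves have at most $n+1$ elements, and the norms of
the $\mathsf L_{\mathbf k}$ of degree $n$ take finitely many values.
Hence, with constants depending on $n$,
\begin{equation}\label{disc}
\nu[(\xi-E_{x+b_i}\xi)^2]\asymp
\sum_{j=1}^n\ \sum_{\mathbf x:\,x_j=x}(\partial_{j,i}\tilde\xi)(\mathbf x)^2 .
\end{equation}

Define
$\Xi_{j,i}(\mathbf x)=(\partial_{j,i}\,\widetilde{\tau_{x_j}\omega_i})(\mathbf x)$,
where $x_j$ in the subscript is held fixed. This field is invariant
under simultaneous translation of all the $x_j$, and it is covariant
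under permutations. By \eqref{disc} it is square summable on the group
$(\bb Z^d)^n/\bb Z^d\cong\bb Z^{d(n-1)}$. Since $\omega$ is closed,
$\Xi$ is a pointwise limit of gradients, so
$\partial_{j,i}\Xi_{j',i'}=\partial_{j',i'}\Xi_{j,i}$.

Take the Fourier transform on this group. The dual variables are
$(p_1,\dots,p_n)$ with $\sum_jp_j=0$, and $\partial_{j,i}$ becomes
multiplication by $D_{j,i}=\exp(\sqrt{-1}\,p_j\cdot e_i)-1$. As
$n\ge2$, the vector $D$ is almost everywhere nonzero. The identities
above then give $\hat\Xi=D\varphi$ for a scalar function
$\varphi\in L^2(|D|^2dp)$. Trigonometric polynomials are dense in this
space. Thus $\Xi$ is an $\ell^2$ limit of gradients of finitely
supported functions on the group. We may take these functions real and
symmetric. Each of them is then the coefficient function of a formal
sum $\sum_x\tau_xF$, with $F$ a polynomial in the range of $\Pi_n$. By
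\eqref{disc}, \eqref{deg} and \eqref{eqv}, the corresponding forms $dF$
converge to $\omega$ in $\bb H$. They belong to $\bb H_0$, as one sees
by truncating $F$.
\end{proof}

\end{document}
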